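\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\algword}{\textnormal{\textsf{WordComp}}}
\newcommand{\states}{\mathcal{S}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title{Sublogarithmic approximation of smallest linear tree grammar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a tree of size $n$ and maximal rank $r$, and let $g$ be the size of its smallest linear
context-free tree grammar. A deterministic linear-time algorithm is given that constructs a grammar for $T$
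of size $\Oh(gr+g\log(n/g)/\log\log(n/g))$. In time $\Oh(gn)$ the term $gr$ can be lowered to
$g\log\min\{r,n/g\}$. The best previous bound, due to Je\.z and Lohrey, was $\Oh(gr+gr\log(n/gr))$.
The result is new already for strings, where it improves the approximation ratio for the smallest grammar
problem from $\Oh(\log n)$ to $\Oh(\log n/\log\log n)$. If sparse learning parity with noise is
subexponentially hard, then this ratio is optimal up to a constant factor, for strings and for trees of rank
$n^{\Oh(1/\log\log n)}$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{grammar-based compressor} stores a word as a context-free grammar that derives this word and nothing else.
Such a grammar is known as a \emph{straight-line program} (SLP). The \emph{approximation ratio} of the compressor
compares the size of its output with the size $g$ of a smallest SLP. For words of length $n$,
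Charikar et al.~\cite{Charikar} and Rytter~\cite{Rytter} achieved the ratio $\Oh(\log(n/g))$ more than twenty years ago.
Later algorithms~\cite{Jez,Sakamoto} have the same ratio and, to our knowledge, no better one has been obtained in polynomial time.
A comparison with the LZ77 factorisation cannot give a better one, as this factorisation can be smaller than
$g$ by a factor $\Omega(\log n)$~\cite{Bille}. In the other direction, Charikar et al.\ proved that some constant
ratio above $1$ is \textbf{NP}-hard to achieve. They also observed that a ratio $o(\log n/\log\log n)$ would improve
Yao's algorithm for addition chains~\cite{Yao}.

For ranked trees the role of SLPs is taken by \emph{straight-line linear context-free tree grammars}
(SLCF grammars)~\cite{Busatto}. Je\.z and Lohrey~\cite{JL} construct in linear time an SLCF grammar of size
$\Oh(gr+gr\log(n/gr))$, where $n$ is the size of the tree, $r$ the maximal rank of its letters and $g$ the size of its smallest SLCF grammar.
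Gawrychowski and Je\.z~\cite{GJ} reach the same bound through an LZ77 factorisation of trees.
So the known ratio is essentially the product of the rank and the ratio for strings.

In this paper the product becomes a sum, and both of its terms become smaller. We write $\log x$ for $\max\{1,\log_2x\}$ and put
$$
\varphi(x)=\frac{\log x}{\log\log x}.
$$

\begin{theorem}\label{thm:main}
Let $T$ be a tree of size $n$ and maximal rank $r$, whose smallest SLCF grammar has size $g$.
One can deterministically construct an SLCF grammar for $T$
\begin{enumerate}[\upshape(a)]
\item of size $\Oh\big(gr+g\,\varphi(n/g)\big)$ in time $\Oh(n)$;
\item of size $\Oh\big(g\log\min\{r,n/g\}+g\,\varphi(n/g)\big)$ in time $\Oh(gn)$.
\end{enumerate}
Both bounds hold even if parameters count towards the size of the output.
\end{theorem}

As $\varphi(n/g)\le\log r+\log(n/gr)$, part (a) is never asymptotically worse than the bound of~\cite{JL}.
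Part (b) gives the ratio $\Oh(\log(n/g))$ for all ranks, and the ratio $\Oh(\log n/\log\log n)$ whenever
$r\le n^{\Oh(1/\log\log n)}$. Strings are the case $r=1$; see also Theorem~\ref{thm:word}.
We prove a matching lower bound under a cryptographic assumption, the subexponential hardness of
sparse learning parity with noise (Assumption~\ref{ass:lpn} in Section~\ref{sec:lower}).

\begin{theorem}\label{thm:lower}
Under Assumption~\ref{ass:lpn} there is a constant $c_0>0$ such that no polynomial-time algorithm, deterministic or randomised,
approximates the smallest SLCF grammar within $c_0\log n/\log\log n$ for all large $n$.
This holds already for $r=1$, and for SLPs over a two-letter alphabet.
\end{theorem}

The algorithm first cuts the minimal dag of $T$ into paths and reads them as a word.
This word is parsed into blocks at the scales $1,B,B^2,\ldots$, where $B$ is a small power of $\log(n/g)$, so
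only $\Oh(\varphi(n/g))$ scales matter. Each scale has roughly $g$ different blocks, and we have to assemble
a typical block from a \emph{constant} number of parts.
To see why this is possible, take a rule $A\to XY$ of an optimal grammar.
At scales far below the lengths of $X$ and $Y$ the rule only creates an isolated junction, and
at scales far above the shorter of the two lengths it creates very few new factors.
Hence the rule contributes to the junction-free factors essentially at one scale only.
At a typical scale there are therefore far fewer junction-free factors than blocks. So
the parts of a block on either side of its junction are shared with many other blocks, and
the algorithm can find them by counting.

\medskip
\paragraph{\bf Related work on grammar-based compression}
The greedy heuristic, long a candidate for a much better ratio on strings, was recently shown to have ratio
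$\Omega(\log n/\log\log n)$~\cite{Hucke}.
Minimal dags were combined with string compression, applied to sequences of children, in~\cite{BLMN},
and dags are cut into paths in the balancing theorem of~\cite{GJL}.
Our Lemma~\ref{lem:structure} is a variant of the parameter reduction of Lohrey, Maneth and
Schmidt-Schau\ss~\cite{LMS}, which also underlies the handle grammars of~\cite{JL}.

\medskip
\paragraph{\bf Techniques taken from other work}
The parsing in Section~\ref{sec:parsing} is a locally consistent parsing in the tradition of~\cite{MSU} and of
recompression~\cite{Jez}. It uses deterministic coin tossing~\cite{CV} and, as in~\cite{BGP,KRRW}, merges only
blocks below a length threshold. The quantity $\delta$ comes from~\cite{RRRS,CEKNP}, and powers are built from large digits as in~\cite{Yao}.
Counting factors by the rules that they cross goes back to~\cite{Charikar}.
Section~\ref{sec:handles} combines spanning trees in the Hamming metric, used for related purposes in~\cite{BL,GHN},
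with balanced merging as in~\cite{Ghosh}. The use of noisy parities to make a structured matrix look random is due to
Alekhnovich~\cite{Alekhnovich}; see also the trapdoored matrices of~\cite{BN,VZ}.

\medskip
\paragraph{\bf Computational model}
The model is that of~\cite{JL}: a RAM with words of $\Oh(\log n)$ bits, and letters that are integers bounded by a polynomial in $n$.
Radix sort then groups equal sequences of integers from a range of size $m$ in time linear in $m$ plus their total length.

\section{Preliminaries}

\subsection{Trees}
Trees are rooted and ordered, and a node with letter $f$ has $\rank(f)$ children.
Letters of rank $0$ are \emph{constants}. In a \emph{pattern} some leaves may instead carry pairwise different
\emph{parameters} $y,y_1,y_2,\ldots$; the word ``tree'' is reserved for patterns without parameters.

A \emph{state} is an expression $f(s_1,\ldots,s_k)$, where $k=\rank(f)\ge1$ and each $s_i$ is a tree or the symbol $*$.
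The trees among the $s_i$ are its \emph{side trees}. The \emph{distance} of two states with the same letter is the number
of arguments in which they differ. A \emph{handle} is a state with exactly one $*$.
For a handle $h$ and a tree $t$, the tree $h(t)$ arises by putting $t$ in place of $*$.
For a word $\alpha=h_1\cdots h_j$ of handles, $\alpha(t)=h_1(\cdots h_j(t)\cdots)$.

\subsection{Grammars and their size}
An \emph{SLCF grammar} has for each of its ranked nonterminals $A$ one rule $A(y_1,\ldots,y_{\rank(A)})\to p$, where
$p$ is a pattern over letters and nonterminals that contains each of these parameters once and no others.
The rules must be acyclic, so a start nonterminal of rank $0$ derives a unique tree.
As in~\cite{JL}, the \emph{size} is the number of non-parameter nodes in the right-hand sides, and $g$ refers to this measure.
In the upper bounds we shall count the parameters of the output as well.

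An \emph{SLP} has for each nonterminal $A$ one rule $A\to\alpha$, where $\alpha$ is a nonempty word of letters and nonterminals, and is acyclic.
Its size is the total length of the right-hand sides, and $\val(X)$ is the word derived by the symbol $X$.
Up to constant factors in the size, SLPs for $a_1\cdots a_n$ are the same as SLCF grammars for the tree $a_1(\cdots a_n(\bot)\cdots)$.

\subsection{Covers}
A \emph{binary system} is an SLP without a start symbol in which all rules have the form $A\to XY$.
A \emph{$\gamma$-cover} of a word $w$ consists of a binary system with at most $\gamma$ rules and a factorisation of $w$ into at most
$\gamma$ nonempty \emph{pieces}, each of which is a letter or a factor of some $\val(A)$.
An SLP of size $g$ for $w$ yields a $g$-cover with one piece. The core of the paper is the following statement.

\begin{theorem}\label{thm:word}
There is a deterministic linear-time algorithm \algword{} that, given a word $w$ of length $n$, returns an SLP for $w$.
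If $w$ has a $\gamma$-cover, then this SLP has size $\Oh(\gamma\,\varphi(n/\gamma))$.
\end{theorem}

\subsection{Notational conventions}
In the description and analysis of \algword{}, $n$ is the length of the word $w$.
The \emph{positions} $0,\ldots,n$ lie between the letters and at the two ends.
The \emph{interval} $[a,b]$ contains the positions $a,\ldots,b$, has length $b-a$ and \emph{spells} the factor $w[a+1]\cdots w[b]$.
Two intervals \emph{overlap} if they share at least two positions.
Up to constant factors, $\varphi(x)$ is non-decreasing and $\varphi(x)/x$ is non-increasing. In particular it suffices to prove
Theorem~\ref{thm:word} for the least possible $\gamma$.

\section{Algorithm}

Section~\ref{sec:reduction} turns the tree into a word. The remaining subsections describe \algword.

\subsection{From the tree to a word}\label{sec:reduction}
Assume that $T$ is not a constant, and compute its minimal dag in linear time~\cite{DST}.
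The nodes of the dag are the distinct subtrees of $T$, and $f(t_1,\ldots,t_k)$ has $k$ outgoing edges, leading to $t_1,\ldots,t_k$.
A node is \emph{private} if it is not a constant and has exactly one incoming edge.
An edge from $t$ to $t'$ is a \emph{path edge} if $t'$ is the only private child of $t$.
The path edges partition the nodes into disjoint paths, whose first nodes we call \emph{heads}.
The tree $T$ and all constants are heads, and so is every node entered by an edge that is not a path edge.

For a non-constant node $t$, let $h(t)$ be the handle obtained by replacing one child of $t$ with $*$:
the child reached by the path edge if there is one, and the first child otherwise. All side trees of $h(t)$ are heads.
For a non-constant head $t$ with path $t=t_1,\ldots,t_j$ put $w_t=h(t_1)\cdots h(t_j)$. Then $t=w_t(t')$ for a head $t'$.
Let $w$ be the concatenation of all words $w_t\#_t$, where the $\#_t$ are distinct separators.
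Then $|w|\le2|T|$, and the letters of $w$ can be numbered in linear time by radix sort.

For every non-constant head $t$ we introduce a nonterminal $X_t$ of rank $0$; for a constant $t$ let $X_t=t$.
For every handle $h=f(t_1,\ldots,*,\ldots,t_k)$ in $w$ we introduce the \emph{handle rule}
\begin{equation}\label{eq:handle}
H_h(y)\to f(X_{t_1},\ldots,y,\ldots,X_{t_k}).
\end{equation}

\begin{lemma}\label{lem:assemble}
An SLP of size $s$ for $w$ can be turned in linear time into an SLCF grammar for $T$ that consists of the
handle rules and of further rules of total size $\Oh(s)$.
\end{lemma}

\begin{proof}
Delete the unreachable nonterminals. A nonterminal whose value contains a separator occurs only once in the derivation,
so all of them can be expanded in the start rule without increasing the size. The start rule then contains, between its separators,
a word $\beta_t$ that derives $w_t$ for each non-constant head $t$. Replace every handle $h$ by $H_h$ and regard all symbols as unary.
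Replace the start rule by the rules $X_t\to\beta_t(X_{t'})$, where $t=w_t(t')$, and every other rule $A\to\alpha$ by $A(y)\to\alpha(y)$.
The side trees of the handles in $w_t$, as well as $t'$, are proper subtrees of $t$. So by induction on $|t|$ the rules are acyclic
and $X_t$ derives $t$. The start nonterminal is $X_T$.
\end{proof}

\subsection{Parameters}
Let $d_t$ be the number of distinct factors of $w$ of length $t$, and put
$$
\delta=\max_{t\ge1}d_t/t,\qquad \lambda=\lceil n/\delta\rceil .
$$
Since $d_t$ equals $n-t+1$ minus the number of entries of the LCP array that are at least $t$,
these numbers are computable in linear time~\cite{KSB}.
If $\lambda$ is smaller than a sufficiently large constant $\lambda_0$, then \algword{} returns the single rule $S\to w$.
Otherwise let $D$ be the largest power of two with $D\le(\log\lambda)^{1/40}$, and put
$$
B=D^2,\qquad \tau_k=B^k .
$$

\subsection{Parsing}\label{sec:parsing}
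A \emph{parsing} divides $[0,n]$ into intervals called \emph{blocks}, whose ends are \emph{cuts}. Each block has a \emph{name}.
Initially the blocks have length one and are named by their letters.
In round $j=1,2,\ldots$ a block is \emph{short} if its length is less than $\theta_j=2^{\lceil j/6\rceil}$, and we do the following.

\begin{enumerate}[(R1)]
\item Merge every maximal sequence of $p\ge2$ consecutive short blocks with the same name $u$.
The result gets a fresh name determined by $(u,p)$. By maximality, adjacent short blocks now have different names.
\item Colour the names with $0,\ldots,\lambda-1$ so that at most a $1/\lambda$ fraction of the pairs of adjacent short blocks is monochromatic.
For each monochromatic pair, declare the position between the two blocks \emph{exceptional}, and recolour the left block
with $\lambda$ or $\lambda+1$ according to the parity of its index in the parsing. Now adjacent short blocks have different colours.
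\item Twice, simultaneously for all short blocks, replace the colour $x$ by $2i+(\text{bit $i$ of $x$})$.
Here $i$ is the lowest bit in which $x$ differs from the colour of the right neighbour, and $i=0$ if there is no short right neighbour.
Adjacent short blocks keep different colours, and the number of colours drops to $q=\Oh(\log\log\lambda)$.
\item For each of the $q$ colours in turn, pair every unpaired short block of this colour with its right neighbour,
provided that the latter is short and unpaired. Finally merge each pair, and give it a fresh name determined by its two names.
\end{enumerate}

A name determines the word that its block spells, and also the names of the blocks from which it was formed.
A position that is declared exceptional in some round is called exceptional throughout.

Let $K$ be the least integer with $\tau_K>n$. For $0\le k\le K$ let $\Pi_k$ be the parsing after $6k\log B$ rounds,
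the \emph{parsing of level $k$}, and let $\Pi_{-1}=\Pi_0$. All rounds that precede $\Pi_k$ have $\theta_j\le\tau_k$. We stop at $\Pi_K$.

\begin{lemma}\label{lem:sparse}
From the end of round $6i$ on, no two adjacent blocks are both shorter than $2^i$. Consequently,
an interval of length $\ell$ meets $\Oh(1+\ell/\tau_k)$ blocks of $\Pi_k$, the parsing $\Pi_K$ has one block,
and there are at most $24n/\lambda$ exceptional positions. All rounds together take time $\Oh(n)$.
\end{lemma}

\begin{proof}
The first claim is trivial for $i=0$ and is preserved by merging. Suppose that after round $6i$ two adjacent blocks are both shorter than $2^i$,
and let $I$ be their union. In each of the last six rounds $I$ consisted of at least two blocks, all of them short, and no pair crossed an end of $I$.
Since (R4) leaves no two adjacent short blocks unpaired, each of these rounds merged a pair inside $I$.
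So after round $6i-6$ the interval $I$ had at least eight blocks, and by induction at least four of them had length at least $2^{i-1}$.
This contradicts $|I|<2^{i+1}$.

Hence each of the rounds $6i+1,\ldots,6i+6$ sees at most $2n/2^i$ pairs of adjacent blocks, which gives the bound on the exceptional positions.
It also gives the running time, once each round is linear in the number of blocks.
Names are assigned by radix sort, after renumbering the names in use.
In (R2) we colour the names one at a time. If a name takes part in $e$ pairs with names coloured earlier, then one of the first
$\min\{\lambda,e+1\}$ colours makes at most $e/\lambda$ of these pairs monochromatic, and it is found in time $\Oh(e+1)$.
Step (R3) uses a table of size $\Oh(\lambda)$, computed once, and (R4) uses bucket sort. The additive $\Oh(q)$ per round is negligible.
\end{proof}

Two intervals $[a,b]$ and $[a+\Delta,b+\Delta]$ are \emph{twins} if they spell the same word and contain no exceptional position.
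A parsing \emph{agrees on them with margin $\rho$} if a position $x\in[a+\rho,b-\rho]$ is a cut exactly when $x+\Delta$ is,
and every block inside $[a+\rho,b-\rho]$ has the same name as its shift by $\Delta$.

\begin{lemma}\label{lem:local}
The initial parsing agrees on twins with margin $0$, and the parsing after round $j$ agrees on twins with margin $D\theta_j$.
In particular $\Pi_k$ does so with margin $D\tau_k$.
\end{lemma}

\begin{proof}
The first claim is clear. Suppose that at some moment of round $j$ the parsing agrees with margin $\rho$, and let $x$ be a cut at distance at least
$\rho+\ell\theta_j$ from $a$ and $b$. Walk from $x$ in either direction over at most $\ell$ blocks, stopping before the first block that is not short.
The corresponding walk from $x+\Delta$ sees the same names and stops at the corresponding place. None of the visited blocks ends at an exceptional position,
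so none is recoloured in (R2).

Whether (R1) removes $x$ is decided by these walks with $\ell=1$.
Whether (R2)--(R4) remove $x$ is decided by them with $\ell=q+3$. Indeed, the final colour of a block depends on at most two further blocks,
and during each of the $q$ turns of (R4) the status of a block changes only according to its own and its neighbours' colours and statuses.
Names of merged blocks depend only on the names of their parts.
So round $j$ increases the margin by at most $(q+4)\theta_j$. The total is at most $12(q+4)\theta_j$, which is at most $D\theta_j$ for $\lambda\ge\lambda_0$.
\end{proof}

A block of $\Pi_k$ is \emph{long at level $k$} if its length exceeds $\tau_{k+1}$.
Blocks made by (R4) are shorter than $2\tau_k$. So a long block was made by (R1) from $p$ blocks with some name $u$,
of length $|u|<\tau_k$. We call $u$ its \emph{base} and $p$ its \emph{exponent}.

\begin{lemma}\label{lem:exponent}
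A block that is long at exactly $\ell\ge1$ levels has exponent $p\le B^{\ell+2}$.
\end{lemma}

\begin{proof}
Let $k_0\ge1$ be the first level that has this block. Two blocks named $u$ were adjacent in $\Pi_{k_0-1}$ or later, so
$|u|\ge\tau_{k_0-1}$ by Lemma~\ref{lem:sparse}. The block is not merged before it is short. Hence it is long at every level
$k\ge k_0$ with $\tau_{k+1}<p|u|$, and so $p|u|\le\tau_{k_0+\ell+1}$.
\end{proof}

\subsection{Creating the rules}
Level by level, we give every block of $\Pi_k$ a symbol that derives the word it spells. At level $0$ this is the letter itself.

The \emph{targets} of level $k\ge1$ are the blocks of $\Pi_k$ that are not long and, for every long block of $\Pi_k$ that is not a block of
$\Pi_{k-1}$, the first copy of its base. Targets of one level do not overlap, have length at most $\tau_{k+1}$, and their ends are cuts of $\Pi_{k-1}$.
At level $k$, the \emph{code} of an interval whose ends are cuts of $\Pi_{k-2}$ is the sequence of the names of its blocks in $\Pi_{k-2}$.
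Let $N_k$ be the number of distinct codes of targets. A nonempty sequence of names is \emph{frequent} if it is a factor of at least $B^6$ of these $N_k$ codes.

For every base $u$ of a long block we keep a \emph{table} with a symbol for each power $u^{aD^i}$, where $1\le a\le D$ and
$D^i$ is at most the largest exponent of a long block with base $u$. The table is created once, from a symbol for $u$, with one binary rule per new entry.

\begin{algorithm}[H]
\caption{\algword$(w)$, for $\lambda\ge\lambda_0$}
\begin{algorithmic}[1]
\State compute $\Pi_0,\ldots,\Pi_K$
\For{$k\gets1,\ldots,K$}
 \For{every frequent sequence $v$ of length at least two}
  \State derive $v$ from the symbols of its longest proper prefix and its last name \label{line:frequent}
 \EndFor
 \For{each of the $N_k$ codes}
  \State choose one target with this code, its \emph{representative}
  \State split it into fewest parts, each a block of $\Pi_{k-1}$ or an interval with a frequent code
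  \State create a rule that lists these parts, and use it for all targets with this code \label{line:target}
 \EndFor
 \For{every name of a long block of $\Pi_k$ that is not a block of $\Pi_{k-1}$}
  \State create a rule with one table entry for each nonzero $D$-ary digit of its exponent \label{line:power}
 \EndFor
\EndFor
\State \Return the rules, with the symbol of the block of $\Pi_K$ as start symbol
\end{algorithmic}
\end{algorithm}

Prefixes of frequent sequences are frequent, and long blocks that already belong to $\Pi_{k-1}$ keep their symbols.
So every rule refers to symbols created earlier (we treat frequent sequences by increasing length), and the output is an SLP for $w$.

By Lemma~\ref{lem:sparse} a target has $\Oh(B^2)$ blocks in $\Pi_{k-1}$, and its code has length $\Oh(B^3)$ and thus $\Oh(B^6)$ factors.
Therefore
\begin{equation}\label{eq:frequent}
\text{there are $\Oh(N_k)$ frequent sequences at level $k$.}
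\end{equation}
Let $R_k$ and $U_k$ be the numbers of distinct names and distinct bases of the blocks that are long at level $k$. Define
$$
\cost_k=(\text{size of the rules of level $k$ from lines~\ref{line:frequent} and~\ref{line:target}})+R_k+DU_k .
$$

\begin{lemma}\label{lem:cost}
The output has size $\Oh(\sum_k\cost_k)$ and is computed in time $\Oh(n+B^{\Oh(1)}\sum_k\cost_k)$. Moreover, $\cost_k=\Oh(n/\tau_{k-1})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exponent}, the exponent of a block that is long at $\ell$ levels has $\Oh(\ell)$ digits.
So the rules from line~\ref{line:power} have total size $\Oh(\sum_kR_k)$, and the tables have total size $\Oh(D\sum_kU_k)$.

Equal codes are grouped by radix sort in time linear in the number of blocks of $\Pi_{k-2}$, which sums to $\Oh(n)$.
Sorting all factors of the distinct codes and splitting each representative by dynamic programming take additional time $B^{\Oh(1)}N_k$, and $N_k\le\cost_k$.

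Finally, $\Pi_{k-1}$ has $\Oh(n/\tau_{k-1})$ blocks, as $\tau_{k-1}\le n$. Their number bounds $N_k$ and the size of the rules from line~\ref{line:target}.
The last claim follows from~\eqref{eq:frequent} and $U_k\le R_k\le n/\tau_{k+1}$.
\end{proof}

\section{Size of the grammar}

We first show that the word obtained from $T$ has an $\Oh(g)$-cover. Then we bound the cost of a level of \algword{} in terms of a cover.
Neither the optimal grammar nor the cover is known to the algorithm.

\subsection{Normal form}\label{sec:normal}
Take a smallest SLCF grammar for $T$, without rules $A(y)\to y$, and regard patterns up to renaming of parameters.
A right-hand side with $s$ non-parameter nodes is assembled from its symbols by $s-1$ substitutions.
So there is a \emph{construction list} for $T$. It starts with at most $g$ patterns $f(y_1,\ldots,y_{\rank(f)})$, continues with at most $g$ patterns,
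each obtained by substituting an earlier pattern for one parameter of an earlier pattern, and ends with $T$.
We delete the entries that are not needed for $T$.

\begin{lemma}[{cf.~\cite{LMS}}]\label{lem:structure}
There are a set $Z$ of at most $2g$ subtrees of $T$ that contains $T$ and all its constants, a set $\states$ of at most $2g$ states,
and a binary system with at most $2g$ rules whose letters are handles, such that:
\begin{enumerate}[\upshape(i)]
\item Every state in $\states$ has the form $f(*,\ldots,*)$ or arises from another state in $\states$ by replacing one $*$ with a tree.
\item Every non-constant subtree of $T$ has the form $\beta(z)$, where $z\in Z$ and $\beta$ is a single handle or a nonempty suffix of some $\val(A)$.
All handles of $\beta$ belong to $\states$ and have their side trees in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a node of a pattern \emph{open} if its subtree contains a parameter. The state of an open non-parameter node is obtained from its subtree
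by replacing the open children with $*$. A \emph{spine} is a maximal downward path of nodes with exactly one open child; we read it as a word of handles.

We go through the construction list and maintain the following for all patterns seen so far. Those that are trees belong to $Z$.
The states of their open nodes belong to $\states$ and have their side trees in $Z$. Each of their spines is a single handle or some $\val(A)$.
For the initial entries, put the constants into $Z$ and the states $f(*,\ldots,*)$ into $\states$.
Now let $p'$ be substituted for the parameter $y$ of $p$, and let $\alpha$ be the spine of $p$ that ends at the parent of $y$, or the empty word if there is none.

If $p'$ has a parameter, then no state changes. The only possible new spine is $\alpha$ followed by the spine that starts at the root of $p'$, and one new rule suffices.

If $p'$ is a tree, then $p'\in Z$, and we add $\alpha(p')$ to $Z$. If $y$ was the only parameter of $p$, this tree is the new pattern.
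Otherwise it is a child of a node $v$ that had at least two open children. In the state of $v$ one $*$ is replaced with $\alpha(p')$; we add the
result to $\states$. All other nodes that remain open keep their states. If the new state is a handle, then it joins the spines directly above and below $v$,
if any, and two new rules suffice.

This proves (i) and the size bounds. Moreover, each non-constant element of $Z$ was first added as $\alpha(z)$ for some $z\in Z$ and some nonempty spine $\alpha$.
A subtree of $\alpha(z)$ is $\beta(z)$ for a nonempty suffix $\beta$ of $\alpha$, or is a subtree of $z$ or of a side tree.
The latter are smaller elements of $Z$. As $T\in Z$, (ii) follows by induction.
\end{proof}

\begin{lemma}\label{lem:cover}
The word $w$ from Section~\ref{sec:reduction} has an $18g$-cover. It contains at most $8g$ distinct handles, each at distance at most $2$ from a state in $\states$.
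\end{lemma}

\begin{proof}
By Lemma~\ref{lem:structure}(ii), each node of the dag has at most one edge to a node outside $Z$. Each node outside $Z$ has an incoming edge.
Counting these edges, we see that at most $|Z|$ nodes outside $Z$ have more than one incoming edge.
Any other head $t\notin Z$ is private, so its parent has a second private child, which must be in $Z$.
This child determines the parent, and the parent determines $t$. Hence at most $3|Z|\le6g$ nodes are heads or belong to $Z$.

Cut the paths of non-constant nodes before every node of $Z$. This gives at most $6g$ segments $t_1,\ldots,t_j$ with $t_2,\ldots,t_j\notin Z$.
Write $t_1=h_1\cdots h_m(z)$ as in Lemma~\ref{lem:structure}(ii). Suppose that $t_i=h_i\cdots h_m(z)$ with $i\le m$ and $i<j$.
The child $t_{i+1}$ is not in $Z$, so it is not a side tree of $h_i$. Thus $h(t_i)=h_i$ and $t_{i+1}=h_{i+1}\cdots h_m(z)$, where $i<m$ because $z\in Z$.
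By induction, $h(t_1)\cdots h(t_{j-1})=h_1\cdots h_{j-1}$, and this word is empty or an admissible piece.
The remaining handle $h(t_j)$ is at distance at most $2$ from $h_j\in\states$, since both arise from $t_j$ by replacing one child with $*$.

So each segment gives at most two pieces and at most one handle outside $\states$. The separators are at most $6g$ further pieces.
\end{proof}

\subsection{Types and marks}
Let now $w$ be any word of length $n$, and fix a $\gamma$-cover of $w$ with least $\gamma$.
The \emph{weight} of a nonterminal with rule $A\to XY$ is
$$
\wt(A)=\min\{|\val(X)|,|\val(Y)|\}.
$$
For each piece of length at least two, fix an occurrence in some $\val(A)$ and consider the derivation tree of $A$.
Every position strictly inside the piece separates the two children of exactly one node of this tree. The \emph{nonterminal} and \emph{weight} of the position are those of the node.
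Every interval of length at least two within the piece has a lowest node that spans it, and the position separating the children of this node is strictly inside the interval.
The \emph{type} of the interval consists of the nonterminal $A'$ of this node and the offset of the interval in $\val(A')$.

\begin{lemma}\label{lem:types}
\leavevmode
\begin{enumerate}[\upshape(a)]
\item Two different intervals of the same length and type spell the same word and do not overlap.
\item For a fixed length $t$, at most $\min\{t-1,\wt(A)\}$ types have the nonterminal $A$.
\item Two different positions of weight greater than $L$ in the same piece have distance greater than $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Different pieces do not overlap, and neither do different nodes with the same nonterminal in one derivation tree.

(b) Let $A\to XY$. The interval takes $i$ letters from $\val(X)$ and $t-i$ from $\val(Y)$, where $1\le i\le|\val(X)|$ and $1\le t-i\le|\val(Y)|$.

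(c) One of the two nodes is not an ancestor of the other. Its span extends by more than $L$ to both sides of its own position, and the other position is not strictly inside this span.
\end{proof}

\begin{lemma}\label{lem:lambda}
We have $n/\lambda\le\delta\le3\gamma$ and $\gamma=\Oh(n\lambda^{-1/3})$. In particular, $\varphi(\lambda)=\Oh(\varphi(n/\gamma))$.
\end{lemma}

\begin{proof}
Every letter of $w$ is a piece or occurs in a rule, so $d_1\le3\gamma$. An interval of length $t\ge2$ has a type or crosses the end of a piece,
so $d_t\le2\gamma(t-1)$ by Lemma~\ref{lem:types}. For the second claim, cut $w$ into $\lceil n/t\rceil$ pieces of length
$t=\lceil\lambda^{1/3}\rceil$, the last one possibly shorter. They spell at most $\delta t+1$ distinct words, each of which needs fewer than $t$ rules.
As $\delta\le2n/\lambda$, this is an $\Oh(n\lambda^{-1/3})$-cover.
\end{proof}

If $\lambda<\lambda_0$, then $n=\Oh(\gamma)$ and Theorem~\ref{thm:word} holds. So assume $\lambda\ge\lambda_0$.
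Fix a level $1\le k\le K$ and put
$$
\sigma=\tau_{k-1},\qquad L=3\tau_{k+1},\qquad M=\sum_{A:\ \wt(A)\le L}\wt(A),\qquad \mu_k=M/L .
$$
The contributions of one nonterminal to $\mu_1,\mu_2,\ldots$ are zero at first, and then form a geometric sequence with ratio $1/B$ and first term at most $1$. Hence
\begin{equation}\label{eq:mass}
\sum_k\mu_k\le2\gamma .
\end{equation}
Our aim is the bound $\cost_k=\Oh(\gamma+B^{18}\mu_k)$.

Let $P$ consist of the exceptional positions and the ends of the pieces, including $0$ and $n$.
By Lemmata~\ref{lem:sparse} and~\ref{lem:lambda}, $|P|=\Oh(\gamma)$.
A \emph{mark} is a position that is in $P$ or has weight greater than $L$. It is \emph{regular} if its distance from $P$ exceeds $L$, and \emph{irregular} otherwise.
An interval is \emph{clean} if it contains no mark. We use four facts.

\begin{enumerate}[(M1)]
\item \emph{There are $\Oh(\gamma)$ irregular marks.}
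Charge an irregular mark outside $P$ to a nearest position of $P$. By Lemma~\ref{lem:types}(c) each position is charged at most once from either side.
\item \emph{Any two regular marks have distance greater than $L$.}
If they lie in one piece, this is Lemma~\ref{lem:types}(c). Otherwise a position of $P$ lies between them.
\item \emph{If $x$ and $x'$ are regular marks with the same nonterminal $A$, then $[x-L,x+L]$ and $[x'-L,x'+L]$ are twins.}
Both avoid $P$, and as $\wt(A)>L$ both are copies of the same part of $\val(A)$.
\item \emph{The clean intervals of a fixed length $t\ge2$ have at most $M$ types, and those of the same type are twins.}
A clean interval lies within a piece, and the nonterminal of its type has weight at most $L$. So Lemma~\ref{lem:types}(a) and (b) apply.
\end{enumerate}

\subsection{Codes far from the marks}
Call a sequence of names \emph{plain} if it is the code of an interval that has length between $1$ and $\tau_{k+1}$ and
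distance greater than $3\sigma$ from every mark.

\begin{lemma}\label{lem:plain}
There are $\Oh(B^{10}\mu_k)$ plain sequences.
\end{lemma}

\begin{proof}
For a plain sequence take an interval $[a,b]$ as in the definition, and let $t$ be the multiple of $\sigma$ with $b-a+3\sigma\le t<b-a+4\sigma$.
Consider the $\sigma$ intervals of length $t$ that start at $a-\sigma-i$ for $0\le i<\sigma$.
They lie in $[a-3\sigma,b+3\sigma]$, so they are clean. They all contain $[a-\sigma,b+\sigma]$, so they overlap and have distinct types by Lemma~\ref{lem:types}(a).
Assign the sequence to the $\sigma$ pairs (length, type) obtained in this way.

There are $\Oh(B^2)$ possible values of $t$, and so by (M4) there are $\Oh(B^2M)$ pairs.
Clean intervals with the same pair are twins, and $\Pi_{k-2}$ agrees on them with margin $\sigma$ by Lemma~\ref{lem:local}.
Hence all sequences assigned to one pair are factors of a single sequence of $\Oh(B^3)$ names, and there are $\Oh(B^6)$ of them.
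The number of plain sequences is therefore $\Oh(B^8M/\sigma)$, and $M/\sigma=3B^2\mu_k$.
\end{proof}

\subsection{The cost of representing powers}

\begin{lemma}\label{lem:long}
$R_k=\Oh(\gamma)$.
\end{lemma}

\begin{proof}
For a long block $I$ of $\Pi_k$, let $\hat I$ be $I$ extended by $D\tau_k$ on both sides.
Any position is within distance $D\tau_k$ of only $\Oh(1)$ non-overlapping intervals longer than $\tau_{k+1}$. So $\hat I$ meets $P$ for only $\Oh(\gamma)$ long blocks.

For every other long block, $\hat I$ has a type. Fix its nonterminal $A$ and regard $I$ and $\hat I$ as intervals of $\val(A)$.
Let $J$ be a second such block for the same $A$, and suppose that in $\val(A)$ an end $x$ of $J$ lies strictly inside $I$.
Then $[x-D\tau_k,x+D\tau_k]$ lies in both $\hat I$ and $\hat J$. This gives twins in $w$ such that the centre of exactly one of them is a cut of $\Pi_k$,
contrary to Lemma~\ref{lem:local}. So in $\val(A)$ the blocks $I$ and $J$ coincide or do not overlap.
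If they coincide, they have the same name, again by Lemma~\ref{lem:local}.
All of these blocks are within distance $D\tau_k$ of the position that separates the children of $A$. Hence $A$ accounts for $\Oh(1)$ names.
\end{proof}

\begin{lemma}\label{lem:bases}
$DU_k=\Oh(\gamma+B\mu_k)$.
\end{lemma}

\begin{proof}
For each of the $U_k$ bases choose one long block of $\Pi_k$ with this base. Put $t=3D\tau_k$.

Suppose that a chosen block contains no clean interval of length $2t$. Then the first $\tau_{k+1}$ positions strictly inside it include at least
$\lfloor\tau_{k+1}/(2t+1)\rfloor\ge\lfloor D/7\rfloor$ marks, and by (M2) at most one of these is regular. By (M1) there are $\Oh(\gamma/D)$ such blocks.

Every other chosen block contains $t$ pairwise overlapping clean intervals of length $t$, and these have $t$ distinct types.
We claim that no type occurs for two bases. Take two such intervals of the same type, in blocks made by (R1) in rounds $j\le j'$ from the bases $u$ and $u'$.
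They are twins, so the parsings after all rounds up to level $k$ agree on their middle thirds, which have length $D\tau_k\ge2\tau_k$.
After round $j$ the first middle third contains no cut. After round $j'-1$ the second one contains a cut, because $|u'|<\tau_k$. Hence $j=j'$.
After round $j-1$ the first middle third contains a whole block. This block is named $u$ and its counterpart is named $u'$, so $u=u'$.
By (M4) there are thus at most $M/t=D\mu_k$ blocks of this kind.
\end{proof}

\subsection{The cost of representing targets}

\begin{lemma}\label{lem:codes}
$N_k=\Oh(\gamma+B^{10}\mu_k)$.
\end{lemma}

\begin{proof}
A name determines its code, so the targets that are copies of bases have at most $R_k=\Oh(\gamma)$ codes. The other targets are blocks of $\Pi_k$.
Those at distance greater than $3\sigma$ from all marks have plain codes, which are counted by Lemma~\ref{lem:plain}.
By Lemma~\ref{lem:sparse} each mark is within distance $3\sigma$ of $\Oh(1)$ blocks of $\Pi_k$, so by (M1) the irregular marks account for $\Oh(\gamma)$ targets.
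A target within distance $3\sigma$ of a regular mark $x$ lies in $[x-L+D\tau_k,\,x+L-D\tau_k]$.
By (M3) and Lemma~\ref{lem:local}, applied to $\Pi_k$ and $\Pi_{k-2}$, the $\Oh(1)$ codes of these targets depend only on the nonterminal of $x$.
So the regular marks account for $\Oh(\gamma)$ codes.
\end{proof}

\begin{lemma}\label{lem:level}
$\cost_k=\Oh(\gamma+B^{18}\mu_k)$.
\end{lemma}

\begin{proof}
In view of~\eqref{eq:frequent} and Lemmata~\ref{lem:long}--\ref{lem:codes}, only the rules from line~\ref{line:target} remain to be estimated.

Call a representative \emph{bad} if its code has a factor that is plain but not frequent.
Each such factor occurs in fewer than $B^6$ codes, so by Lemma~\ref{lem:plain} there are $\Oh(B^{16}\mu_k)$ bad representatives.
Each can be split into its $\Oh(B^2)$ blocks of $\Pi_{k-1}$, so their rules have total size $\Oh(B^{18}\mu_k)$.

Call a block of $\Pi_{k-1}$ \emph{dirty} if it is within distance $3\sigma$ of a mark. By Lemma~\ref{lem:sparse} each mark makes $\Oh(1)$ blocks dirty.
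Split a representative that is not bad into its dirty blocks and the maximal stretches of other blocks.
The code of each stretch is plain, hence frequent. So this splitting is admissible, and the rule has size at most $1+2e$, where $e$ is the number of dirty blocks in the representative.
By (M2) and $\tau_{k+1}+6\sigma\le L$, at most one regular mark is within distance $3\sigma$ of a given representative.
As representatives do not overlap, the irregular marks contribute $\Oh(\gamma)$ dirty blocks to all of them together.
So these rules have total size $\Oh(N_k+\gamma)$.
\end{proof}

\subsection{Total cost and running time}

\begin{proof}[Proof of Theorem~\ref{thm:word}]
By Lemmata~\ref{lem:cost} and~\ref{lem:lambda}, the levels with $\tau_{k-1}\ge\lambda$ cost $\Oh(n/\lambda)=\Oh(\gamma)$ in total.
There are at most $1+\log\lambda/\log B=\Oh(\varphi(\lambda))$ other levels. By Lemma~\ref{lem:level} and~\eqref{eq:mass},
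$$
\sum_k\cost_k=\Oh\big(\gamma\,\varphi(\lambda)+B^{18}\gamma\big)=\Oh(\gamma\,\varphi(\lambda)),
$$
because $B^{18}\le(\log\lambda)^{9/10}$. By Lemmata~\ref{lem:cost} and~\ref{lem:lambda} the output has size $\Oh(\gamma\,\varphi(n/\gamma))$,
and the running time is $\Oh\big(n+n\lambda^{-1/3}(\log\lambda)^{\Oh(1)}\big)=\Oh(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $n=|T|$ again. The word from Section~\ref{sec:reduction} has length at most $2n$ and, by Lemma~\ref{lem:cover}, an $18g$-cover.
So \algword{} returns an SLP of size $\Oh(g\,\varphi(n/g))$. There are at most $8g$ handle rules, each of size at most $r+1$.
Lemma~\ref{lem:assemble} completes the proof.
\end{proof}

\section{Improved representation of handles}\label{sec:handles}

So far the rank enters only through the rules~\eqref{eq:handle}. Part (b) of Theorem~\ref{thm:main} follows when they are replaced according to the next lemma.

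\begin{lemma}
In time $\Oh(gn)$ one can construct rules of total size $\Oh(g\log\min\{r,n/g\})$ in which every $H_h$ derives the right-hand side of~\eqref{eq:handle}.
\end{lemma}

\begin{proof}
Fix a letter $f$ of rank $r_f\ge1$ that occurs in $T$. Let $m_f$ be the number of distinct handles in $w$ with letter $f$, let
$s_f$ be the number of states in $\states$ with letter $f$, and put $G_f=s_f+m_f$. Then $\sum_fG_f\le10g$.
By Lemma~\ref{lem:structure}(ii), $\states$ contains a handle with letter $f$. By (i) this handle is reached from $f(*,\ldots,*)$ in $r_f-1$ steps within $\states$, so $r_f\le G_f$.

Compute a minimum spanning tree of the $m_f$ handles with respect to their distance, and list them in preorder.
By Lemmata~\ref{lem:structure}(i) and~\ref{lem:cover}, the handles and the $s_f$ states can be connected by edges of total length at most $s_f+2m_f\le2G_f$.
Walking around a tree and skipping vertices at most doubles its length. So the minimum spanning tree has length at most $4G_f$,
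and the distances of consecutive handles in our list sum to at most $8G_f$.

Halve the list recursively. This gives a binary tree of sublists of height $\lceil\log_2m_f\rceil$.
For each sublist $I$ introduce a nonterminal $H_I$ that derives $f(\xi_1,\ldots,\xi_{r_f})$, where $\xi_i=X_t$ if all handles in $I$ have the side tree $t$ as their $i$-th argument,
and $\xi_i$ is a parameter otherwise. For a sublist with a single handle $h$ this is $H_h$.
The rule for the whole list has size $1+r_f$. If $J$ is a half of $I$, then $H_J$ has a rule $H_J(\ldots)\to H_I(\ldots)$ in which every argument on the right is a parameter or some $X_t$.
This rule has size $1+\rank(H_I)$.

At every parameter of $H_I$, with at most one exception, two consecutive handles of $I$ differ.
So the ranks at depth $j$ sum to at most $m_f+8G_f\le9G_f$. They also sum to at most $2^jr_f$. The rules for $f$ therefore have size
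$$
\Oh\Big(G_f+\sum_{j=0}^{\lceil\log_2m_f\rceil}\min\{2^jr_f,\,G_f\}\Big)=\Oh\Big(G_f\log_2\Big(2+\frac{m_fr_f}{G_f}\Big)\Big).
$$
Put $V=\sum_fm_fr_f$. Then $V\le8gr$, and $V\le n$ because the dag has fewer than $n$ edges.
By concavity of the logarithm, and since $x\log_2(2+V/x)$ increases with $x$, the total size is
$\Oh(g\log_2(2+V/g))=\Oh(g\log\min\{r,n/g\})$.
Side trees are nodes of the dag and are compared in constant time, so Prim's algorithm needs time $\Oh(\sum_fm_f^2r_f)=\Oh(gn)$.
\end{proof}

\section{Lower bound}\label{sec:lower}

We use the hardness of learning parity with noise for sparse equations. Assumptions of this kind go back to Alekhnovich~\cite{Alekhnovich} and are used,
for instance, in~\cite{ABW} and, with subexponential security, in~\cite{RVV}. The statement below becomes weaker as $\varepsilon$ decreases.

\begin{assumption}\label{ass:lpn}
There are an integer $c\ge3$ and a rational $\varepsilon>0$ with the following property.
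Let $\Lambda$ be a matrix over $\mathbb F_2$ with $\nu$ columns and $\lceil\nu^{1+\varepsilon}\rceil$ independent rows, each uniform among the vectors with exactly $c$ ones.
Let $s$ and $u$ be uniform vectors, and let the entries of $e$ be $1$ with probability $\nu^{-\varepsilon}$, all independently.
Then no randomised algorithm with running time $2^{\nu^{\varepsilon}}$ distinguishes $(\Lambda,\Lambda s+e)$ from $(\Lambda,u)$
with advantage at least $\nu^{-\varepsilon}$ for all large $\nu$.
\end{assumption}

Put $d=\lfloor\nu^{\varepsilon/2}\rfloor$ and $m=\nu d$, and keep only the first $m$ rows of $\Lambda$.
As in the reduction from addition chains in~\cite{Charikar}, we encode $x\in\{0,\ldots,2^d-1\}^m$ by the word
$$
w_x=a^{c2^d+x_1}\,b\;a^{c2^d+x_2}\,b\cdots a^{c2^d+x_m}\,b ,
$$
which we also regard as a tree with $r=1$. For large $\nu$ its size $n$ satisfies $2^d\le n\le2^{2d}$.

We compare a uniform $x$ with the following \emph{planted} one. Choose uniform $d$-bit numbers $S_1,\ldots,S_\nu$, and $d$-bit numbers $E_1,\ldots,E_m$ whose bits are $1$
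with probability $\nu^{-\varepsilon}$, all independently. Computing in the integers, let
$$
z_i=E_i+\sum_{l:\ \Lambda_{il}=1}S_l,\qquad x_i=z_i\bmod2^d .
$$

\begin{lemma}\label{lem:gap}
There are constants $c_1,c_2>0$ such that, with probability $1-o(1)$, the smallest grammar for $w_x$ has size at most $c_1m$ for planted $x$, and size greater than $c_2md/\log m$ for uniform $x$.
\end{lemma}

\begin{proof}
For planted $x$, derive the words $a^{2^j}$, $0\le j\le d$, by doubling. From these derive the nonempty words $a^{S_l}$, at total cost at most $\nu d=m$.
As $z_i<(c+1)2^d$, we have $c2^d+x_i=z_i+q_i2^d$ with $0\le q_i\le c$.
So in the start rule the $i$-th run of $a$'s needs at most $2c$ symbols, plus one for every bit of $E_i$ that is $1$.
The expected total number of these bits is $md\nu^{-\varepsilon}=o(m)$, and Markov's inequality gives the first claim.

Over two unary letters and one constant, each step of a construction list (Section~\ref{sec:normal}) is specified by two earlier entries.
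So only $2^{\Oh(g\log g)}$ trees have a grammar of size at most $g$. For $g=c_2md/\log m$ and small $c_2$ this number is at most $2^{md/2}$, whereas there are $2^{md}$ distinct words $w_x$.
\end{proof}

\begin{lemma}\label{lem:hybrid}
Under Assumption~\ref{ass:lpn}, no randomised algorithm with running time $2^{\Oh(d)}$ distinguishes planted from uniform $x$ with advantage at least $1/3$ for all large $\nu$.
\end{lemma}

\begin{proof}
For $0\le j\le d$ let $\mathcal D_j$ be the distribution obtained from the planted one by keeping the bits $0,\ldots,j-1$ of each $x_i$ and replacing the others with independent uniform bits.
Then $\mathcal D_0$ is uniform and $\mathcal D_d$ is planted.
Let $s^{(j)}$ and $e^{(j)}$ be the vectors of the $j$-th bits of the $S_l$ and of the $E_i$. In the planted distribution the vector of the $j$-th bits of the $x_i$ is
$$
\Lambda s^{(j)}+e^{(j)}+\kappa^{(j)}\quad\text{over }\mathbb F_2,
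$$
where $\kappa^{(j)}$, the vector of the parities of the carries, depends only on $\Lambda$ and on the vectors $s^{(j')},e^{(j')}$ with $j'<j$.

Given a challenge $(\Lambda,v)$, choose $j\in\{0,\ldots,d-1\}$ uniformly and sample $s^{(j')},e^{(j')}$ for all $j'<j$.
They determine $\kappa^{(j)}$ and the bits of $x$ below $j$. Use $v+\kappa^{(j)}$ as the $j$-th bits, and choose the higher bits uniformly.
The result has distribution $\mathcal D_{j+1}$ if $v=\Lambda s+e$, and $\mathcal D_j$ if $v$ is uniform.
Running the supposed algorithm on it and summing over $j$, we obtain advantage at least $1/(3d)\ge\nu^{-\varepsilon}$ in time $2^{\Oh(d)}\le2^{\nu^{\varepsilon}}$, for large $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that a polynomial-time compressor achieves the ratio $c_0\varphi(n)$ with probability at least $1/2$.
Run it on $w_x$, which takes time $2^{\Oh(d)}$, and accept if the returned grammar has size at most $c_2md/\log m$.
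By Lemma~\ref{lem:gap} a uniform $x$ is accepted with probability $o(1)$.
Since $\log m=\Oh(\log d)$, we have $\varphi(n)=\Oh(d/\log m)$. So if $c_0$ is small enough, then $c_0\varphi(n)\cdot c_1m\le c_2md/\log m$,
and a planted $x$ is accepted with probability at least $1/2-o(1)$. This contradicts Lemma~\ref{lem:hybrid}.
\end{proof}

\section{Conclusions}

The smallest SLCF grammar can be approximated within $\Oh(\log(n/g))$ for every rank, and within $\Oh(\log n/\log\log n)$ for strings and for ranks up to $n^{\Oh(1/\log\log n)}$.
Under Assumption~\ref{ass:lpn} the latter ratio is optimal. The following questions remain open.

\subsubsection*{Very large ranks}
For $r=n^{\omega(1/\log\log n)}$ the upper and lower bounds differ, by a factor of at most $\Oh(\log\log n)$.
We do not know whether the term $\log r$ is necessary, nor whether part (b) of Theorem~\ref{thm:main} can be achieved in linear time.

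\subsubsection*{Worst-case hardness}
Theorem~\ref{thm:lower} rests on an average-case assumption. It would be desirable to derive it from $\mathbf P\ne\mathbf{NP}$ or from the exponential time hypothesis.
Its hard instances consist of long runs, so it says nothing about grammars that allow rules $A\to X^p$ at unit cost.

\subsubsection*{Practical applications}
The gain of $\log\log n$ is purely asymptotic: we did not optimise the exponents, and the constant $\lambda_0$ is enormous.
The constructions of Sections~\ref{sec:reduction} and~\ref{sec:handles} involve only small constants and can be combined with any grammar-based string compressor.
We have not tested how well this works on real data.

\end{document}
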